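\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\renewcommand\H{{\mathbf{H}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\T{{\mathcal{T}}}
\newcommand\W{{\mathcal{W}}}
\newcommand\K{{\mathcal{K}}}
\newcommand\m{{\mathfrak{m}}}
\newcommand\eps{{\varepsilon}}
\newcommand\inn{{\mathrm{in}}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{conjecture}[subsection]{Conjecture}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[Wave maps into negatively curved targets]{Wave maps into negatively curved targets. Blowup and a sharp regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wave maps from $\R^{1+2}$ to hyperbolic space are globally regular. We show that this does not extend to all complete negatively curved targets: for the surface $du^2+e^{u^2}dv^2$, of curvature $-(1+u^2)$, there are smooth compactly supported radial data with energy arbitrarily close to $2\pi$ which blow up in finite time. The example is optimal in the radial class. If the curvature of a Cartan--Hadamard manifold is at least $-(\Lambda^2+o(1))d^2$ at distance $d$ from a base point, then radial wave maps of energy less than $2\pi/\Lambda$ are globally regular. For data without symmetry, we extend global regularity from hyperbolic space to its rapidly decaying perturbations that contain no harmonic spheres.
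\end{abstract}

\maketitle

\section{Introduction}

This paper asks how far the large data regularity theorem for two-dimensional wave maps into hyperbolic space extends to other negatively curved targets. We begin with the definitions.

Let $(N,g)$ be a complete smooth Riemannian manifold. A smooth map $\phi$ from a region of Minkowski space $\R^{1+2}$ to $N$ is a \emph{wave map} if
\begin{equation}\label{wm}
(\phi^*\nabla)^\alpha\partial_\alpha\phi=0.
\end{equation}
By \emph{classical data} we mean a smooth pair $(\phi_0,\phi_1):\R^2\to TN$ with $\phi_0$ constant and $\phi_1$ zero outside a compact set. Such data generate a unique smooth solution on a maximal interval $[0,T_*)$. It obeys finite speed of propagation and conserves the energy
$$\E(\phi):=\frac12\int_{\R^2}|\partial_t\phi|^2+|\nabla_x\phi|^2\,dx;$$
see \cite{ss}. The solution \emph{blows up} if $T_*<\infty$. It is \emph{radial} if it depends only on $t$ and $r=|x|$.

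For $N=\H^m$ there is no blowup. This follows from the main theorem of Tao \cite{tao6}, whose hypotheses were verified in \cite{tao7}, at the end of the programme begun in \cite{tao3}. Krieger and Schlag \cite{ks} gave another proof for $\H^2$. Sterbenz and Tataru \cite{st1}, \cite{st2} showed that for a closed target a singularity always produces a harmonic sphere. In particular there is no blowup when $N$ covers a closed manifold of nonpositive curvature. For $N=S^2$ blowup does occur \cite{kst}, \cite{rs}.

These results support the expectation, going back to Klainerman (see \cite{kl} and the introduction of \cite{ks}), that negative curvature prevents blowup at the critical dimension. With no condition at infinity, the expectation takes the following form.

\begin{conjecture}[Global regularity for negatively curved targets]\label{conj}
If $N$ is complete with sectional curvature at most $-1$, then no wave map from $\R^{1+2}$ to $N$ with classical data blows up.
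\end{conjecture}

The theorems just quoted all constrain $N$ at infinity. So do the radial theorems of Christodoulou and Tahvildar-Zadeh \cite{ctz}, Struwe \cite{struwe} and Zhou \cite{zhou}, which assume either compactness or uniform bounds on a frame and on second fundamental forms. Blowup for negatively curved targets is known in supercritical spatial dimensions: seven \cite{cst}, eight and higher \cite{dg}, and recently six \cite{wei}. We know of no earlier example in two spatial dimensions.

We will disprove Conjecture \ref{conj}, and find the exact amount of curvature growth and energy needed for a radial counterexample.

\subsection{Curvature growth}

Let $N$ be a \emph{Cartan--Hadamard manifold}: complete, simply connected, and of nonpositive sectional curvature. Write $d(p)$ for the distance from a base point, and $-k(p)^2$ for the least sectional curvature at $p$, with $k(p)\geq0$. The quantity
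$$\Lambda(N):=\limsup_{d(p)\to\infty}\frac{k(p)}{d(p)}\in[0,+\infty]$$
does not depend on the base point. It vanishes if the curvature is bounded, or merely $o(d^2)$. Multiplying the metric by a constant leaves the product $\Lambda(N)\E(\phi)$ unchanged.

Our model target is
\begin{equation}\label{model}
N_*:=(\R^2,\ du^2+e^{u^2}dv^2).
\end{equation}
It is complete and real analytic, its curvature is $-(1+u^2)$, and $\Lambda(N_*)=1$.

Here is the heuristic reason that this growth rate is critical. The map $(u(x),t)$ into $N_*$ is a wave map exactly when $-\Delta u=ue^{u^2}$. This is the Euler--Lagrange equation associated with the Moser--Trudinger inequality \cite{moser}. A radial solution with a large maximum $h$ has a core of radius roughly $e^{-h^2/2}$, followed by a logarithmic tail of slope $2/h$; see \cite{ad}, \cite{mm}. The tail carries energy $2\pi+o(1)$, yet $u$ is small at macroscopic distances from the core. One may therefore hope to send $h$ to infinity in finite time while hardly disturbing the solution outside. The singularity then forms by escape to infinity in the target, and no harmonic sphere is involved. A Moser--Trudinger threshold also appears for scalar equations with exponential nonlinearity \cite{imm}.

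\subsection{Main results}

\begin{theorem}[Blowup]\label{blowup}
For every $\eps>0$ there are radial classical data for the target $N_*$, of energy less than $2\pi+\eps$, whose solution $\phi=(u,v)$ has finite lifespan $T_*$. It satisfies $u(t,0)=e^{1/(T_*-t)}$, and its energy in the disc $|x|\leq T_*-t$ tends to $2\pi$ as $t\to T_*$. In particular, Conjecture \ref{conj} is false.
\end{theorem}

The constant $2\pi$ is exact, by the next result.

\begin{theorem}[Radial threshold]\label{threshold}
Let $N$ be a Cartan--Hadamard manifold with $\Lambda(N)<\infty$. Every radial wave map with classical data and
$$\Lambda(N)\,\E(\phi)<2\pi$$
is global and smooth. In particular, if the curvature is $o(d^2)$, this holds at every energy.
\end{theorem}

Nothing is assumed here about derivatives of the curvature, frames or embeddings.

\begin{corollary}[Sharpness]\label{sharp}
Let $m\geq2$.
\begin{itemize}
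\item[(i)] For each $0<\Lambda<\infty$ there is a negatively curved Cartan--Hadamard $m$-manifold with $\Lambda(N)=\Lambda$ for which the infimum of the energies of radial blowup solutions is $2\pi/\Lambda$.
\item[(ii)] Let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a Cartan--Hadamard $m$-manifold, with sectional curvatures between $-(1+d^2)\omega(d)$ and $-1$, which admits radial blowup solutions of arbitrarily small energy.
\end{itemize}
\end{corollary}

Thus even the small energy theorem fails for complete negatively curved targets.

Our last result needs no symmetry of the data. It extends the regularity theorem of \cite{tao6}, \cite{tao7} to targets which in general cover no closed manifold. Let $g_\H$ be the hyperbolic metric.

\begin{theorem}[Perturbations of hyperbolic space]\label{perturb}
Let $g$ be a smooth metric on $\H^m$ such that, for all $k,n\geq0$,
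$$|\nabla^k(g-g_\H)|\lesssim_{k,n}e^{-nd},$$
where norms, derivatives and distances refer to $g_\H$. Suppose that every finite energy harmonic map from $\R^2$ to $(\H^m,g)$ is constant, as is the case if $g$ has nonpositive curvature. Then every wave map into $(\H^m,g)$ with classical data is global and smooth.
\end{theorem}

The perturbation need not be small. By finite speed of propagation, the conclusion extends to arbitrary smooth data.

Two questions remain open. We do not know whether Theorem \ref{threshold} holds without radial symmetry, even for general targets of bounded geometry; Theorem \ref{perturb} is only a partial result in that direction. We also make no claim at the endpoint $\Lambda(N)\E(\phi)=2\pi$.

\section{Notation}

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, and indicate further dependencies of $C$ by subscripts when they matter. We set $\Box:=\partial_t^2-\Delta$ and $a_+:=\max(a,0)$. Subscripts $t,r$ denote partial derivatives.

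A smooth function of $(t,r)$ is \emph{flat} if it vanishes to infinite order on the axis $r=0$. We use the triangles
$$\triangle(t_1,a):=\{(t,r):r\geq0,\ |t-t_1|+r\leq a\}.$$
In the coordinates $(u,v)$ on $N_*$, the radial form of \eqref{wm} is
$$\W(\phi):=\phi_{rr}+\frac1r\phi_r-\phi_{tt}+B(\phi)(\phi_r,\phi_r)-B(\phi)(\phi_t,\phi_t)=0,$$
where $B$ is the bilinear form given by the Christoffel symbols.

\section{Overview of argument}

In this section we deduce Theorems \ref{blowup} and \ref{threshold} and Corollary \ref{sharp} from three statements, which are proved in Sections \ref{range-sec}--\ref{inner-sec}. Theorem \ref{perturb} is proved in Section \ref{perturb-sec}.

\subsection{A continuation criterion}

The only deep result we import is the following combination of \cite[Theorem 1.3]{st2} with the main theorem of \cite{st1}.

\begin{theorem}[Bubbling]\label{bubble}
Suppose that a wave map $\phi$ into a closed manifold $X$, with classical data, blows up. Then a sequence of rescalings $\phi(t_n+r_nt,x_n+r_nx)$ converges strongly in $H^1_{\mathrm{loc}}$ to a Lorentz transform of a nonconstant finite energy harmonic map from $\R^2$ to $X$.
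\end{theorem}

We also use the fact that a finite energy harmonic map from $\R^2$ to a complete manifold of nonpositive curvature is constant \cite{sy}.

\begin{lemma}[Blowup requires escape]\label{escape}
A wave map into a Cartan--Hadamard manifold which has classical data and blows up has unbounded range.
\end{lemma}

\begin{proof}
Suppose the range lies in a closed geodesic ball. A larger geodesic ball is diffeomorphic to a Euclidean ball, so it embeds isometrically as an open subset of a closed manifold $X$. The solution still blows up as a map into $X$. The harmonic map given by Theorem \ref{bubble} takes values in the smaller ball, and so is constant, a contradiction.
\end{proof}

For a radial solution, escape can only happen near the axis. Indeed, on a bounded time interval $\phi$ equals a constant $\phi(\infty)$ for $r\geq R_0$, and Cauchy--Schwarz gives
\begin{equation}\label{offaxis}
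\operatorname{dist}(\phi(t,r),\phi(\infty))\lesssim\E(\phi)^{1/2}\big(\log(R_0/r)\big)_+^{1/2}.
\end{equation}

\subsection{The threshold}

Theorem \ref{threshold} follows at once from Lemma \ref{escape}, a time translation, and the next proposition.

\begin{proposition}[Range bound]\label{range}
Let $N$ be Cartan--Hadamard with $\Lambda(N)<\infty$, and let $\phi$ be a radial wave map on $[t_0,0)\times\R^2$ with classical data. Let $E_0$ be the limit as $t\to0$ of its energy in the disc $|x|\leq|t|$. If $\Lambda(N)E_0<2\pi$, then $\phi$ has bounded range.
\end{proposition}

\subsection{Construction of the singularity}

We reverse time, so that the singularity forms as $t$ decreases to $0$. We prescribe the solution on the axis and evolve it outwards in $r$. The main work is to cross the core and the tail, and to show that the solution emerges very close to the wave map $(0,t)$.

\begin{proposition}[Inner solution]\label{inner}
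There are $A\geq2$ and $t_*>0$ with the following property. Put $R(t):=t^{A+1}$. There is a smooth radial wave map $\phi_\inn=(u,v)$ into $N_*$ on $\{0<t<t_*,\ r\leq R(t)\}$ such that:
\begin{itemize}
\item[(i)] $\phi_\inn(t,0)=(e^{1/t},t)$, and $\sup_r|v(t,r)|\to0$ as $t\to0$;
\item[(ii)] on $R(t)/8\leq r\leq R(t)$, the function $\phi_\inn-(0,t)$ and each of its derivatives are $O(t^n)$ for every $n$;
\item[(iii)] the energy in $r\leq R(t)$ tends to $2\pi$ as $t\to0$.
\end{itemize}
\end{proposition}

The rest of the light cone is filled in by the following lemma.

\begin{lemma}[Sideways evolution]\label{side}\
\begin{itemize}
\item[(i)] Consider solutions of $\W(\phi)=0$ that are $C^1$ on $\triangle(t_1,a)$, smooth for $r>0$, and have $\phi_r=0$ on the axis. Two such solutions that agree on the axis are equal.
\item[(ii)] Let $\Phi$ and $\mathcal R$ be smooth near $(t_1,0)$ in $\{r\geq0\}$, with $\mathcal R$ flat. For small $a$ there is a flat $\chi$ on $\triangle(t_1,a)$ with $\W(\Phi+\chi)=\W(\Phi)-\mathcal R$ for $r>0$. It vanishes on each subtriangle $\triangle(t',a')$ on which $\mathcal R$ vanishes.
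\item[(iii)] Every smooth curve in $N_*$ is locally the restriction to the axis of a smooth radial wave map.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{blowup}]
Take $\beta\in C_c^\infty((1/8,1))$ equal to $1$ on $[1/4,1/2]$. Define
$$\Phi:=(0,t)+\beta(r/R(t))\big(\phi_\inn-(0,t)\big)\quad\hbox{for }t>0,$$
and $\Phi:=(0,t)$ for $t\leq0$. Let $\mathcal R$ equal $\W(\Phi)$ on $\{t>0,\ r\geq R(t)/3\}$ and zero elsewhere. Note that $\W(\Phi)=0$ for $R(t)/4\leq r\leq R(t)/2$, and that $(0,t)$ is a solution. By Proposition \ref{inner}(ii), $\Phi$ and $\mathcal R$ are smooth near the origin. The function $\mathcal R$ is flat, since $r$ is comparable to $t^{A+1}$ on its support.

Lemma \ref{side}(ii) gives $\chi$ on some $\triangle(0,a)$. The region $\{t>0,\ r\leq R(t)/2\}$ contains the triangle $\triangle(t,r)$ for each of its points $(t,r)$, because $R'\leq1$ for small $t$. As $\mathcal R$ vanishes in this region, so does $\chi$. We can therefore define a smooth radial wave map $\phi$ on $\triangle(0,a)\cap\{t>0\}$ by
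$$\phi:=\phi_\inn\ \hbox{ for }r\leq R(t)/2,\qquad\phi:=\Phi+\chi\ \hbox{ for }r\geq R(t)/3.$$
For $r\geq R(t)/3$ its derivatives are bounded, and $\phi=O(t+r)$.

Let $t_1>0$ be small. Multiply the coordinates of $(\phi,\phi_t)$ at time $t_1$ by a smooth cutoff which is $1$ for $r\leq t_1$, is $0$ for $r\geq2t_1$, and has gradient $O(1/t_1)$. This gives radial classical data. The region $r\geq R(t_1)$ contributes $O(t_1^2)$ to their energy, so the total energy tends to $2\pi$ as $t_1\to0$.

Solve backwards in time from these data. For as long as it exists, the solution agrees with $\phi$ in the cone $r\leq t$. It cannot blow up at a positive time, since its range would then be bounded by \eqref{offaxis}, contrary to Lemma \ref{escape}. It does blow up at $t=0$, since $u(t,0)=e^{1/t}$. Its energy in $r\leq t$ is that of $\phi_\inn$ in $r\leq R(t)$, up to $O(t^2)$. Replacing $t$ by $t_1-t$ finishes the proof.
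\end{proof}

For small $t_1$ the data just constructed, and the solution in the cone, take values in the strip $|v|\leq1$. We use this in the next proof.

\begin{proof}[Proof of Corollary \ref{sharp}]
First let $m=2$. For $\lambda>0$ put $f_\lambda(u):=e^{\lambda u^2/2}$. The metric $du^2+f_\lambda^2dv^2$ is isometric to $\lambda^{-1}$ times \eqref{model}. It has curvature $-(\lambda+\lambda^2u^2)$ and growth rate $\Lambda=\lambda$, so (i) follows from Theorems \ref{blowup} and \ref{threshold}.

For (ii), choose $v_n>0$ with $v_{n+1}\geq v_n+3$ and $\omega(v_n)\geq(n+1)^2$. Take a smooth partition of unity $(\beta_n)_{n\geq1}$ on $\R$ with $\beta_n=1$ on $[v_n-1,v_n+1]$ and $\beta_1=1$ on $(-\infty,v_1]$, such that only $\beta_n,\beta_{n+1}$ are nonzero on $[v_n,v_{n+1}]$. Consider
$$du^2+f^2dv^2,\qquad f(u,v):=\sum_n\beta_n(v)f_n(u).$$
As $f\geq1$, this metric is complete and $d\geq(u^2+v^2)^{1/2}$, with base point the origin. Its curvature is $-f_{uu}/f$. On $v_n\leq v\leq v_{n+1}$ we have
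$$1\leq f_{uu}/f\leq(n+1)^2(1+u^2)\leq(1+d^2)\omega(d),$$
and $f_{uu}/f=1+u^2$ for $v\leq v_1$. The strip $|v-v_n|\leq1$ contains a rescaled copy of the data and the cone solution above, with energy $O(1/n)$. By finite speed of propagation these data blow up.

To raise the dimension by one, replace $g$ by $dy^2+\cosh^2(y)\,g$. The slice $y=0$ is totally geodesic, and the projection onto it does not increase distances. Every sectional curvature of the new metric is a convex combination of $-1$ and a sectional curvature of $g$ at the projected point. So the blowup solutions, the value of $\Lambda$, and the bounds in (ii) are all preserved.
\end{proof}

\section{The range bound}\label{range-sec}

We now prove Proposition \ref{range}. The idea is to add a multiple of the local energy to a convex function of $\phi$, so as to obtain a subsolution of the linear wave equation.

\subsection{The energy potential}

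Let $e:=\frac12(|\phi_t|^2+|\phi_r|^2)$, and define
$$M(t,r):=\int_0^re(t,r')\,r'dr'.$$
This is a smooth nonnegative radial function on $[t_0,0)\times\R^2$. Conservation of energy and momentum give
$$M_t=r\langle\phi_t,\phi_r\rangle,\qquad M_{tt}=re_r+|\phi_r|^2.$$
Since $\Delta M=re_r+2e$, we obtain
\begin{equation}\label{boxM}
\Box M=-|\phi_t|^2.
\end{equation}
This identity is familiar from cylindrical gravitational waves, where $M$ corresponds to Thorne's C-energy \cite{thorne}. As $|M_t|\leq M_r$, the quantity $M(t,|t|)$ decreases to its limit $E_0/2\pi$.

For $t_0\leq\tau<0$, let $M^\tau$ be the free wave with the same Cauchy data as $M$ at time $\tau$. It is smooth on all of $\R^{1+2}$.

\begin{lemma}[Value at the tip]\label{tip}
We have $\limsup_{\tau\to0}M^\tau(0,0)\leq E_0/2\pi$.
\end{lemma}

\begin{proof}
Let $\K$ be the forward fundamental solution, equal to $(2\pi)^{-1}(t^2-|x|^2)^{-1/2}$ for $t>|x|$ and zero otherwise. For a spacetime point $p$ with time in $[\tau,0)$, \eqref{boxM} gives
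\begin{equation}\label{duhamel}
M^\tau(p)=M(p)+\int_{\tau<t'<0}\K(p-q)|\phi_t(q)|^2\,dq,\qquad q=(t',x').
\end{equation}
Let $p\to0$ along the axis. By Fatou's lemma,
$$Z(\tau):=\int_{\tau<t'<0}\K(-q)|\phi_t(q)|^2\,dq$$
is finite. Hence $Z(\tau)\to0$ as $\tau\to0$.

Take a smooth $\beta\geq0$ of integral one supported in $\{-2<t<-1,\ |x|<1\}$, and put $\beta_s(p):=s^{-3}\beta(p/s)$. We claim that, uniformly in $s>0$,
\begin{equation}\label{kernel}
\int\beta_s(p)\K(p-q)\,dp\lesssim\K(-q).
\end{equation}
By homogeneity we may take $s=1$. The left side vanishes unless $b:=-t'-|x'|>0$, in which case $\K(-q)$ is comparable to $(|t'|b)^{-1/2}$. For $|t'|\leq10$ the left side is bounded, which suffices. For $|t'|>10$ and $p=(t,x)$ in the support of $\beta$,
$$\K(p-q)\lesssim|t'|^{-1/2}(t-t'-|x-x'|)^{-1/2}$$
where the last bracket is positive, and $\K(p-q)=0$ elsewhere. That bracket equals $b+O(1)$. Integrating first in $t$ gives the bound $|t'|^{-1/2}(1+b)^{-1/2}$, which proves \eqref{kernel}.

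Now integrate \eqref{duhamel} against $\beta_s$ and let $s\to0$. On the support of $\beta_s$ we have $M(t,r)\leq M(t,|t|)$. Thus $M^\tau(0,0)\leq E_0/2\pi+O(Z(\tau))$.
\end{proof}

\subsection{Conclusion of the argument}

Choose $\Lambda'>\Lambda(N)$ with $\Lambda'E_0<2\pi$, and put $F:=(1+d^2)^{1/2}$, a smooth function on $N$. On a ball about the base point where the curvature lies in $[-k^2,0]$, Hessian comparison gives
$$0\leq\Hess d\leq k\coth(kd)\,g\leq(k+1/d)\,g,$$
and hence $0\leq\Hess F\leq(k+1)g$. So there is $C_0$ such that, for every $X\geq1$,
\begin{equation}\label{hess}
0\leq\Hess F\leq(\Lambda'X+C_0)\,g\quad\hbox{on }\{F\leq X\}.
\end{equation}

By Lemma \ref{tip} and continuity, we may fix $\tau<0$, $\eps>0$ and a spacetime neighbourhood $\mathcal U$ of the origin on which $\Lambda'M^\tau\leq1-\eps$. For $\tau<t_1<0$, let $X$ be the supremum of $F(\phi)$ on the slab $[\tau,t_1]\times\R^2$. On this slab, \eqref{wm} and \eqref{hess} give
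$$\Box F(\phi)=\Hess F(\phi_t,\phi_t)-\Hess F(\phi_r,\phi_r)\leq(\Lambda'X+C_0)|\phi_t|^2.$$
By \eqref{boxM}, it follows that $\Box\big(F(\phi)+(\Lambda'X+C_0)M\big)\leq0$. Since $\K\geq0$ and $M\geq0$,
$$F(\phi)\leq F^\tau+(\Lambda'X+C_0)M^\tau,$$
where $F^\tau$ is the free wave with the data of $F(\phi)$ at time $\tau$.

On $\mathcal U$ the right side is at most $(1-\eps)X+C$, with $C$ independent of $t_1$. Outside $\mathcal U$, the function $F(\phi)$ is bounded independently of $t_1$, by \eqref{offaxis} and smoothness before time $0$. Hence $X$ is bounded independently of $t_1$. This proves Proposition \ref{range}.

\section{Sideways evolution}

Here we prove Lemma \ref{side}. The argument is of standard Fuchsian type; compare \cite{bg}.

For a function $\chi$ put $\chi_\pm:=\sqrt r(\chi_r\pm\chi_t)$. The equation $\chi_{rr}+\chi_r/r-\chi_{tt}=\mathcal F$ becomes
\begin{equation}\label{char}
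(\partial_r\mp\partial_t)\chi_\pm=-\frac{\chi_\mp}{2r}+\sqrt r\,\mathcal F.
\end{equation}
From any point of a triangle, both characteristics run to the axis inside the triangle.

Suppose that $\chi=0$ on the axis, that $S(r):=\sup_{t,\pm}|\chi_\pm(t,r)|$ is $o(\sqrt r)$, and that
$$|\mathcal F|\leq C(|\chi|+|\chi_r|+|\chi_t|)+C_1r^n.$$
We have $\sqrt r|\chi|\leq r\int_0^rS(r')\,dr'/r'$. Integrating \eqref{char} from the axis gives $S\leq Y$, where $Y(0)=0$ and
$$Y'=\frac S{2r}+2CS+Cr\int_0^r\frac{S(r')}{r'}\,dr'+C_1r^{n+1/2}\leq\Big(\frac1{2r}+C'\Big)Y+C_1r^{n+1/2}.$$
As $Y=o(\sqrt r)$, Gronwall's inequality yields
\begin{equation}\label{gron}
S(r)\lesssim C_1r^{n+3/2}.
\end{equation}
Applied to the difference of two solutions, with $C_1=0$, this proves (i).

For (ii), $\mathcal F$ is $-\mathcal R$ plus a smooth function of $(t,r,\chi,\chi_r,\chi_t)$ that vanishes with its last three arguments. Regard $\chi_\pm$ as the unknowns, put $\chi:=\int_0^r(\chi_++\chi_-)\,dr'/(2\sqrt{r'})$, and integrate \eqref{char} from the axis. In the norm $\sup r^{-2}|\chi_\pm|$, the term $\chi_\mp/2r$ contributes $1/4$ to the Lipschitz constant, and the other terms contribute $O(a)$. So there is a fixed point for small $a$. Subtracting the two equations \eqref{char} shows that $(\chi_+-\chi_-)/(2\sqrt r)$ is indeed $\chi_t$.

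By \eqref{gron}, $\chi_\pm=O(r^n)$ for all $n$, and $\chi$ vanishes on any subtriangle where $\mathcal R$ does. Difference quotients in $t$ satisfy linear equations of the same form, with sources that are $O(r^n)$ for all $n$. By induction all $t$-derivatives of $\chi_\pm$ exist and are $O(r^n)$, after a slight reduction of $a$. The $r$-derivatives are then obtained from \eqref{char}. So $\chi$ is smooth and flat.

For (iii), seek a formal solution $\sum_k\phi_k(t)r^{2k}$, with $\phi_0$ the given curve. The equation expresses $4k^2\phi_k$ in terms of the earlier coefficients. Borel's lemma gives a smooth function $\Phi$ of $(t,r^2)$ with this expansion. Then $\W(\Phi)$ is flat, and we apply (ii) with $\mathcal R=\W(\Phi)$. The sum $\Phi+\chi$ is smooth as a function of $(t,x)$.

\section{The inner solution}\label{inner-sec}

It remains to prove Proposition \ref{inner}. We solve the equation outwards from the axis in a space of functions holomorphic in $t$. The loss of time derivatives is absorbed by shrinking discs and a weight involving the distance to their boundary, as in the proofs of the Cauchy--Kovalevskaya theorem in \cite{nirenberg}, \cite{walter}.

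\subsection{The ansatz}

Put $\sigma:=\log r$, and write $\T$ for the time derivative at fixed $r$. In terms of
$$Q:=r^2e^{u^2},\qquad j:=e^{u^2}v_\sigma,$$
the radial wave map system for $N_*$ is
\begin{equation}\label{system}
u_{\sigma\sigma}=r^2\T^2u-uQ(\T v)^2+ue^{-u^2}j^2,\qquad j_\sigma=\T(Q\T v).
\end{equation}
Define
$$h:=e^{1/t},\qquad L:=\frac{h^2}2+\log\frac h2,\qquad y:=\sigma+L,$$
$$U:=\log(1+e^{2y}),\qquad u_0:=h-\frac Uh.$$
This is the Liouville profile of height $h$ and radius $e^{-L}$. Direct calculation gives
\begin{equation}\label{profile}
\partial_\sigma^2u_0=-h^{-1}\sech^2y,\qquad r^2e^{u_0^2}=h^{-2}e^{U^2/h^2}\sech^2y.
\end{equation}

\subsection{Complex times}

Fix a small $t_0>0$. In this section $o(1)$ denotes a quantity that tends to zero with $t_0$, uniformly in the other variables. Put
$$H:=h(t_0),\qquad L_0:=L(t_0),\qquad\rho:=10^{-4}t_0^2,\qquad\kappa(t):=L(t)/L_0.$$
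On the complex disc $|t-t_0|\leq2\rho$, both $h/H$ and $\kappa$ are within $10^{-3}$ of $1$. We use a real coordinate $\xi$ in which the core is at rest:
$$\sigma=\kappa(t)\xi,\qquad y=\kappa(t)\eta,\qquad\eta:=\xi+L_0.$$
From now on $\partial_t$ is taken at fixed $\xi$, so that
$$\partial_\sigma=\kappa^{-1}\partial_\xi,\qquad\T=\partial_t-(\kappa'/\kappa)\,\xi\,\partial_\xi.$$
We work on the half-line $\xi\leq\xi_0:=A\log t_0$, and divide it at $\xi_1:=-L_0/2$. Since $\kappa$ is close to $1$,
$$|r|^2\leq e^{1.9\xi},\qquad\tanh y=O(1),\qquad\sech^2y=O(e^{-1.9|\eta|}).$$
Also $U=O(e^{1.9\eta})$ for $\eta\leq0$, while for $\eta\geq0$ we have
\begin{equation}\label{tail}
U=2y+O(1),\qquad u_0=-2\kappa\xi/h+O(H^{-1}\log H).
\end{equation}

The letter $P$ stands for a factor $(|\xi|/\rho)^C$, where $C$ is an absolute constant that may change from line to line. Only finitely many values of $C$ occur in the fixed point argument, and we fix $A$ large compared with all of them. Then
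\begin{equation}\label{P}
Pe^{\xi/10}=o(1)\ \hbox{ for }\xi\leq\xi_0,\qquad Pe^{\xi/H}=o(1)\ \hbox{ for }\xi\leq\xi_1.
\end{equation}
We use these two facts without further comment.

Define
$$\delta(t,\xi):=1-\frac{|t-t_0|}\rho-\frac1{|\xi|}-\frac14\,1_{\xi\geq\xi_1},\qquad D:=\min(1,\xi^2\delta),$$
and let $\Omega:=\{\xi\leq\xi_0,\ \delta>0\}$. The function $\delta$ decreases in $\xi$, and $D=1$ when $|t-t_0|\leq\rho/2$. The jump at $\xi_1$ will let us differentiate contributions from the core without losing a power of $H$. The operator
$$If(t,\xi):=\kappa(t)\int_{-\infty}^\xi f(t,\xi')\,d\xi'$$
inverts $\partial_\sigma$.

A \emph{weight} is a positive function $\mu(\xi)$ whose values at points at most $1$ apart are comparable. We write $\mu_1,\mu_2$ for its first and second integrals from $-\infty$. Thus $\mu\lesssim\mu_1\lesssim\mu_2$.

\begin{lemma}[Integration recovers derivatives]\label{nagumo}
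Let $a\in\{1/4,1/2\}$. Let $f$ be holomorphic in $t$ and measurable in $\xi$, with $|f|\leq\mu D^{-a}$ on $\Omega$. Then for $l=1,2$,
$$|I^lf|\lesssim\mu_l,\qquad|\T^lI^lf|\lesssim P\mu_lD^{-a}.$$
\end{lemma}

\begin{proof}
Fix $(t,\xi)\in\Omega$, write $D=D(t,\xi)$, and let $\xi'=\xi-s$ with $s\geq0$. Then
$$\xi^2\delta(t,\xi')\geq\xi^2\delta(t,\xi)+\frac{|\xi|s}{|\xi|+s}\gtrsim\min(1,D+s).$$
Cauchy's estimate on the disc of radius $\rho\delta(t,\xi')/2$ about $t$ gives, for $k\leq2$,
$$|\partial_t^kf(t,\xi')|\lesssim(\xi^2/\rho)^k\,\mu(\xi')\min(1,D+s)^{-a-k}.$$
Integrate against $s^{l-1}ds$, treating $s\leq1$ and $s\geq1$ separately. The result is $O((\xi^2/\rho)^k\mu_l)$ if $k<l$, and $O((\xi^2/\rho)^k\mu_lD^{-a})$ if $k=l$. Finally, $\T^l$ is a sum of operators $\partial_t^k\partial_\xi^i$ with $k+i\leq l$ and coefficients $O(P)$, and each $\partial_\xi$ removes one integration.
\end{proof}

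\subsection{The fixed point problem}

Our unknowns are two continuous functions $G,z$ on $\Omega$, holomorphic in $t$. We use the norm
$$\|(G,z)\|:=\sup_\Omega\frac{D^{1/2}|G|}\m+\sup_\Omega\frac{D^{1/4}|z|}\mu,$$
with the weights
\begin{align*}
\m&:=H^{-5/2}e^{-|\eta|/2}+H^{-5/2}e^{\xi/H}+H^{-1/2}e^{\xi/2},\\
\mu&:=H^{-7/4}e^{-|\eta|/2}+H^{-1/2}e^{\xi/2}.
\end{align*}
Given $G$, define
$$\psi:=\kappa\int_{-\infty}^\xi\big((y-y')\tanh y\tanh y'+\tanh y-\tanh y'\big)\,G(t,\xi')\,d\xi',$$
where $y'=\kappa(\xi'+L_0)$. The kernel is built from the solutions $\tanh y$ and $y\tanh y-1$ of the linearised Liouville equation, so that
\begin{equation}\label{linear}
\psi_{\sigma\sigma}+2\psi\sech^2y=G.
\end{equation}
Next set
$$u:=u_0+\psi,\qquad Q:=r^2e^{u^2},\qquad j:=\T Iz,$$
$$v:=t+I(e^{-u^2}j),\qquad w:=\T v-1.$$
Define $(\tilde G,\tilde z)$ by
\begin{align}
\tilde G&:=r^2\T^2u+\big[(h^{-1}+2\psi)\sech^2y-uQ\big]-uQ(2w+w^2)+ue^{-u^2}j^2,\label{Gdef}\\
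\tilde z&:=Q-r^2+Qw.\label{zdef}
\end{align}
A fixed point of the map $(G,z)\mapsto(\tilde G,\tilde z)$ gives a solution of \eqref{system} for real $t$. The first equation follows from \eqref{profile}, \eqref{linear} and \eqref{Gdef}. For the second, \eqref{zdef} says that $z=Q\T v-r^2$, and so $j_\sigma=\T z=\T(Q\T v)$ in the sense of distributions.

\begin{lemma}[Pointwise bounds]\label{point}
If $\|(G,z)\|\leq1$, then
\begin{gather*}
|\psi|\lesssim H^{-5/2}(1+\eta_+)\lesssim H^{-1/2},\qquad|\psi_{\sigma\sigma}|\lesssim\m D^{-1/2},\\
|u|\lesssim\min(H,H^{-1/2}|\xi|).
\end{gather*}
Moreover,
\begin{align*}
|Q|&\lesssim H^{-2}e^{-0.9|\eta|},&(1+|u|)|e^{-u^2}|&\lesssim e^{-H^2/20}&&\hbox{for }\xi\leq\xi_1,\\
|Q|&\lesssim e^{0.9\xi},&(1+|u|)|e^{-u^2}|&\lesssim e^{\xi/H}&&\hbox{for }\xi\geq\xi_1.
\end{align*}
\end{lemma}

\begin{proof}
The kernel defining $\psi$ is $O(\xi-\xi')$. As in Lemma \ref{nagumo}, we get $|\psi|\lesssim\m_2$. Now
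$$\m_2\lesssim H^{-5/2}(1+\eta_+)+H^{-1/2}e^{\xi/H}\lesssim H^{-5/2}(1+\eta_+).$$
For the last step, note that $e^{\xi/H}\leq e^{-H/4}$ when $\xi\leq\xi_1$, and $\eta\gtrsim H^2$ otherwise. The bound on $\psi_{\sigma\sigma}$ follows from \eqref{linear}.

For $\eta\leq0$ we have $u=h+O(H^{-1})$ and $u^2-u_0^2=O(1)$. The remaining claims are then immediate from \eqref{profile}.

Let $\eta\geq0$. By \eqref{tail}, $u=-2\kappa\xi/h+O(H^{-1/2})$, so $\operatorname{Re}u^2\geq3\xi^2/H^2-O(1)$. This gives the bounds on $u$ and $e^{-u^2}$, since $\xi_1^2/H^2\geq H^2/16$.

To bound $Q$, write $y=\theta L$ with $\theta=\eta/L_0\in[0,1]$. Then
$$U^2/h^2=2\theta^2L+2\theta^2\log H+O(1),$$
and \eqref{profile} gives
$$|r^2e^{u_0^2}|\lesssim H^{2\theta^2-2}e^{-2\theta(1-\theta)\operatorname{Re}L}\leq H^{2\theta^2-2}e^{-0.99\min(\eta,|\xi|)}.$$
For $\theta\leq1/2$ we have $H^{2\theta^2}\leq H^\theta=e^{o(1)\eta}$. For $\theta\geq1/2$ we use $H^{2\theta^2-2}\leq1$. Lastly,
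$$|u^2-u_0^2|\lesssim H^{-7/2}(1+\eta)(|\xi|+\log H)+H^{-1}\lesssim1+H^{-3/2}\min(\eta,|\xi|).$$
Together these give both bounds on $Q$.
\end{proof}

\begin{lemma}[Smallness of the map]\label{small}
If $\|(G,z)\|\leq1$, then $\|(\tilde G,\tilde z)\|=o(1)$.
\end{lemma}

\begin{proof}
\emph{The terms containing $j$.} For $\xi\leq\xi_1$, Lemma \ref{nagumo} gives
$$|j|\lesssim P\min(1,e^{\eta/2})D^{-1/4}.$$
For $\xi\geq\xi_1$, split the integral $Iz$ at $\xi_1$. The part over $\xi'<\xi_1$ depends on $t$ alone. Because of the jump in $\delta$, it is holomorphic and $O(H^{-7/4})$ on the disc of radius $\rho/8$ about $t$. Its derivative is therefore $O(H^{-7/4}/\rho)=O(H^{-3/2})$. For the other part we apply Lemma \ref{nagumo}, noting that $\mu\lesssim H^{-1/2}e^{\xi/2}$ on $\xi\geq\xi_1$. Thus
$$|j|\lesssim(H^{-3/2}+PH^{-1/2}e^{\xi/2})D^{-1/4}\qquad\hbox{for }\xi\geq\xi_1.$$
Combining these bounds with those for $e^{-u^2}$ in Lemma \ref{point}, we have on all of $\Omega$
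\begin{align}
|v_\sigma|=|e^{-u^2}j|&\lesssim(H^{-3/2}e^{\xi/H}+H^{-1/2}e^{\xi/3})D^{-1/4},\label{vs}\\
(1+|u|)|e^{-u^2}j^2|&\lesssim(H^{-3}e^{\xi/H}+PH^{-1}e^\xi)D^{-1/2}=o(1)\m D^{-1/2}.\label{tilt}
\end{align}
The second bound handles the last term of \eqref{Gdef}.

\emph{The terms containing $w$.} By \eqref{vs} and Lemma \ref{nagumo},
\begin{equation}\label{vw}
|v-t|\lesssim H^{-1/2}e^{\xi/H},\qquad|w|\lesssim PH^{-1/2}e^{\xi/H}D^{-1/4}.
\end{equation}
The bounds on $Q$ show, on either side of $\xi_1$, that
$$P|Q|H^{-1/2}e^{\xi/H}=o(1)\min(\m,\mu).$$
Since $|u|\lesssim P$, this handles $uQ(2w+w^2)$ in \eqref{Gdef} and $Qw$ in \eqref{zdef}.

\emph{The term $r^2\T^2u$.} On the disc $|t-t_0|\leq2\rho$, the function $u_0$ and its first two $\xi$-derivatives are $O(P/H)$. Cauchy's estimate gives $\T^2u_0=O(P/H)$. Since $\psi=I^2\psi_{\sigma\sigma}$, Lemma \ref{nagumo} gives $|\T^2\psi|\lesssim PH^{-1/2}D^{-1/2}$. Hence
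$$|r^2\T^2u|\lesssim PH^{-1/2}e^{1.9\xi}D^{-1/2}=o(1)\m D^{-1/2}.$$

\emph{The bracket in \eqref{Gdef}.} Suppose first that $\eta\leq H^{1/10}$, and put $b:=1+\eta_+$. Then $u=h(1+O(bH^{-2}))$ and $h\psi=O(bH^{-3/2})$. By \eqref{profile},
\begin{align*}
uQ&=uh^{-2}\exp\big(U^2/h^2+2u_0\psi+\psi^2\big)\sech^2y\\
&=h^{-1}\big(1+2h\psi+O(b^2H^{-2})\big)\sech^2y.
\end{align*}
So the bracket is $O(H^{-3}b^2e^{-1.9|\eta|})=o(1)\m$.

If $\eta\geq H^{1/10}$, we bound its terms separately. The first is $O(e^{-1.9\eta})$. The second is $O(H^{-1}e^{-0.9\eta})$ for $\xi\leq\xi_1$, and $O(PH^{-1/2}e^{0.9\xi})$ for $\xi\geq\xi_1$. All of these are $o(1)\m$.

\emph{The term $Q-r^2$.} For $\xi\leq\xi_1$, both $Q$ and $r^2$ are $o(1)\mu$. For $\xi\geq\xi_1$,
$$|Q-r^2|\leq|u|^2\max(|Q|,|r|^2)\lesssim PH^{-1}e^{0.9\xi}=o(1)\mu.\qedhere$$
\end{proof}

At each point of $\Omega$, the values of $\tilde G$ and $\tilde z$ depend holomorphically on $(G,z)$ along every complex line in the open unit ball. By Lemma \ref{small} and Cauchy's estimate, the map has Lipschitz constant $o(1)$ on the closed ball of radius $1/2$, and sends that ball into itself. It therefore has a unique fixed point there when $t_0$ is small. By uniqueness and conjugation symmetry, the fixed point is real for real $t$.

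\subsection{Properties of the solution}

Now restrict to real $t$ with $|t-t_0|\leq\rho/4$.

\emph{Smoothness for $r>0$, and part (ii).} The functions $u,v,u_\xi,v_\xi$ are continuous, and holomorphic in $t$. Write \eqref{system} in the coordinates $(t,\xi)$ and divide the second equation by $e^{u^2}$. The coefficient of the second $\xi$-derivative in each equation is then
$$\kappa^{-2}-r^2\xi^2(\kappa'/\kappa)^2\geq1/2.$$
So higher $\xi$-derivatives can be expressed inductively through derivatives that are at most first order in $\xi$. Thus $(u,v)$ is smooth.

In the range $|\xi|\lesssim\log(1/t_0)$, Lemma \ref{point} and \eqref{vs}, \eqref{vw} bound $(u,v-t)$ and its first $\xi$-derivative by $H^{-1/2}t_0^{-O(1)}$ on the disc $|t-t_0|\leq\rho/2$. Use Cauchy's estimate in $t$, and then the same induction, recalling that $(0,t)$ is a solution. This gives
\begin{equation}\label{flat}
|\partial_{t,r}^\alpha(u,v-t)|\lesssim_\alpha e^{-1/(2t_0)}t_0^{-C_\alpha}\qquad\hbox{at }t=t_0,\quad R(t_0)/8\leq r\leq R(t_0).
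\end{equation}

\emph{Behaviour at the axis.} Keep $t_0$ fixed and let $\xi\to-\infty$. The functions $\psi$, $\T\psi$, $v-t$ and $w$ are $O(Pe^{\xi/H})$, with constants now depending on $t_0$. Hence $(u,v)\to(h,t)$ and $\T(u,v)\to(h',1)$.

By \eqref{zdef}, $z=O(e^{1.9\xi})$ on the disc $|t-t_0|\leq\rho/2$. So $j$ and $v_\sigma$ are $O(e^{1.8\xi})$. By \eqref{system}, the same is true of $u_{\sigma\sigma}$, and thus of $u_\sigma$. Since $r\geq e^{1.1\xi}$, we conclude that $u_r,v_r\to0$.

The solution is therefore $C^1$ up to the axis, where it equals $(e^{1/t},t)$. By Lemma \ref{side}(iii) and (i), it is smooth across the axis as a function of $(t,x)$.

\emph{Patching.} For small $t_0$, the domain of our solution contains $\triangle(t_0,2R(t_0))$. Any two such triangles that meet do so in a triangle, on which the two solutions agree by Lemma \ref{side}(i). They combine to give $\phi_\inn$ on $\{0<t<t_*,\ r\leq R(t)\}$. Parts (i) and (ii) of Proposition \ref{inner} follow from \eqref{vw} and \eqref{flat}.

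\emph{The energy.} At $t=t_0$ we have $\sigma=\xi$, and the energy in $r\leq R(t_0)$ is
$$\pi\int_{-\infty}^{\log R(t_0)}u_\sigma^2+e^{-u^2}j^2+r^2(\T u)^2+Q(1+w)^2\,d\sigma.$$
The second term contributes $o(1)$ by \eqref{tilt}. So does the third, as $\T u=O(P)$, and so does the fourth, by Lemma \ref{point} and \eqref{vw}. Next,
$$|\psi_\sigma|\lesssim\m_1\lesssim H^{-5/2}\min(1,e^{\eta/2})+H^{-3/2}e^{\xi/H}+H^{-1/2}e^{\xi/2},$$
so $\int\psi_\sigma^2\,d\sigma=O(H^{-1})$. Finally, $\partial_\sigma u_0=-(1+\tanh y)/H$, and hence
$$\int_{-\infty}^{\log R(t_0)}(\partial_\sigma u_0)^2\,d\sigma=\frac4{H^2}\big(L_0+O(\log(1/t_0))\big)=2+o(1).$$
The energy thus tends to $2\pi$. This completes the proof of Proposition \ref{inner}.

\section{Perturbations of hyperbolic space}\label{perturb-sec}

We prove Theorem \ref{perturb} by realising $(\H^m,g)$ as a totally geodesic leaf of a foliation of a closed manifold. We may assume $m\geq2$, since for $m=1$ the equation is linear in the arclength coordinate.

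Let $\Gamma\subset SO_0(m,1)$ be a torsion-free cocompact lattice \cite{borel}. Let $Y$ be the projective space of $\operatorname{End}(\R^{m+1})\oplus\R$, on which $\Gamma$ acts by $\gamma[S:s]=[\gamma S:s]$. Put $z_0:=[\mathrm{Id}:1]$, and let $Z$ be the closure of the orbit $\Gamma z_0$. Since $\Gamma$ is discrete, $Z\setminus\Gamma z_0$ lies in the hyperplane $s=0$. For the same reason, $z_0$ has a compact neighbourhood $V$ in the chart $s\neq0$ whose $\Gamma$-translates are pairwise disjoint.

Take a smooth $\beta:Y\to[0,1]$, supported in $V$ and equal to $1$ near $z_0$. For $z\in Y$ define
$$g_z:=g_\H+\sum_{\gamma\in\Gamma}\beta(\gamma^{-1}z)\,\gamma_*(g-g_\H).$$
At most one term of the sum is nonzero, so $g_z$ is a metric on $\H^m$. Also $g_{\gamma z}=\gamma_*g_z$ and $g_{z_0}=g$.

This family is smooth. To see this, let $|\gamma|$ be the distance by which $\gamma$ moves the base point. The $C^k$ norm of $\beta\circ\gamma^{-1}$ is $O_k(e^{C_k|\gamma|})$. On compact subsets of $\H^m$, each derivative of $\gamma_*(g-g_\H)$ is $O(e^{-n|\gamma|})$ for every $n$. The number of $\gamma$ with $|\gamma|\leq R$ grows at most exponentially in $R$. So the series converges locally in every $C^k$.

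Near a point $z\in Z$, each individual term of the series is independent of $z$. Termwise differentiation gives
\begin{equation}\label{geodesic}
\partial_zg_z=0\qquad\hbox{for }z\in Z.
\end{equation}
For such $z$, the metric $g_z$ is either isometric to $g$ or equal to $g_\H$.

The quotient $X:=\Gamma\backslash(\H^m\times Y)$ is a closed manifold which fibres over $\Gamma\backslash\H^m$. Choose a smooth metric on its fibres. Equip $\H^m\times Y$ with the orthogonal sum of $g_z$ and this fibre metric. The sum is $\Gamma$-invariant, so it descends to $X$. The second fundamental form of a slice $\H^m\times\{z\}$ is a multiple of $\partial_zg_z$. By \eqref{geodesic}, the slices with $z\in Z$ are totally geodesic.

Suppose that a wave map $\phi$ into $(\H^m,g)$ with classical data blows up. Then $(\phi,z_0)$ projects to a wave map into $X$. This map also blows up, since a smooth continuation would lift to $\H^m\times Y$. Theorem \ref{bubble} now gives a nonconstant finite energy harmonic map from $\R^2$ to $X$.

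The rescaled solutions take values in the closed set $\Gamma\backslash(\H^m\times Z)$, and are tangent to the foliation by slices. Both properties pass to strong $H^1_{\mathrm{loc}}$ limits. The harmonic map is smooth, so it lifts to a single slice $\H^m\times\{z\}$ with $z\in Z$. We obtain a nonconstant finite energy harmonic map from $\R^2$ into $(\H^m,g)$ or $(\H^m,g_\H)$. The first is excluded by hypothesis and the second by negative curvature. Theorem \ref{perturb} follows.

\end{document}
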